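# The four-sphere has no $C^0$ symplectic structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hofer asked whether a sphere $S^{2n}$, $n\ge 2$, can have an atlas whose transition maps are symplectic homeomorphisms. We prove that it cannot when $n\neq3$. We also show that every closed manifold with such an atlas has mod 3 Chern classes. The proofs use $\mathbb Z/3$-equivariant traces of idempotent microlocal kernels.

## 1. Introduction

A homeomorphism between open subsets of $\mathbb R^{2n}$ is *symplectic* if it is locally a uniform limit of smooth symplectic embeddings. A *$C^0$ symplectic manifold* is a topological manifold with an atlas whose transition maps are symplectic homeomorphisms. Such a manifold is orientable, but it comes with no symplectic form and no tangent vector bundle. In the 1990s Hofer asked whether $S^4$, or any sphere of higher dimension, has such a structure; see [MS, Problem 41] and [Jo].

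The best previous results are these.

* Joksimović [Jo] excluded the spheres $S^{2n}$, $n\geq2$, for symplectic atlases with bi-Lipschitz transition maps.
* Cristofaro-Gardiner and Boyu Zhang [CZ] proved that a $C^0$ symplectic 4-manifold has a bi-Lipschitz structure, which is not known to be symplectic. This excludes certain non-smoothable 4-manifolds. They record Hofer's question as open.

To my knowledge, no obstruction beyond orientability was known for smoothable manifolds, or in any even dimension above four.

**Theorem A.** *Let $M$ be a closed $C^0$ symplectic manifold of dimension $2n\ge2$ with the $\mathbb F_3$-homology of $S^{2n}$. Then $n=1$ or $n=3$. In particular, $S^4$ and the spheres $S^{2n}$ with $n\ge4$ have no $C^0$ symplectic structure.*

A *spherical fibration* will mean a locally constant sheaf of spectra whose stalks are shifts of the sphere spectrum $\mathbb S$. The tangent fibration $S^{TM}$ has stalk $\operatorname{cofib}(\Sigma^\infty_+(M\setminus x)\to\Sigma^\infty_+M)$ at $x$. The inclusion of $x$ defines its zero section $\mathbb S\to S^{TM}$. The reduced powers of its Thom class define classes $q_i\in H^{4i}(M;\mathbb F_3)$. For smooth $M$, these are the Pontryagin classes mod 3.

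**Theorem B.** *For every closed connected $C^0$ symplectic manifold $M^{2n}$ there is a graded ring homomorphism $H^*(BU(n);\mathbb F_3)\to H^*(M;\mathbb F_3)$ commuting with reduced powers. It sends the Pontryagin class $p_i$ to $q_i$, and $c_n$ to the Euler class of one of the two orientations.*

For example, if $n=2$ then $q_1=0$ by Wu's formula, so $c_1^2=2c_2$. Thus $H^2(M;\mathbb F_3)=0$ forces $3\mid\chi(M)$. This excludes $S^4$, and also $\#^k(S^1\times S^3)$ for $k\not\equiv1 \pmod 3$.

Both theorems follow from the next one. Let $\Lambda$ be the $6n$-skeleton of the standard cell structure on $B\mathbb Z/3$, and let $\nu$ be its standard complex line bundle.

**Theorem C.** *Let $M^{2n}$ be a closed connected $C^0$ symplectic manifold. There are a spherical fibration $\xi$ over $M\times\Lambda$, a map $e:\mathbb S\to\xi$, and a point $x_0\in M$ such that:*

1. *over $M\times\{pt\}$, $e$ is isomorphic to the zero section of $S^{TM}$;*
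2. *over $\{x_0\}\times\Lambda$, $e$ is isomorphic to the zero section of $S^{n\nu}$.*

For an almost complex manifold one could take $\xi=S^{TM\otimes_{\mathbb C}\nu}$. So this obstruction vanishes for $S^6$, and **that case of Hofer's question is not settled here**.

**Method and credit.** The key idea comes from Bingyu Zhang [Z1], building on Tamarkin [Ta] and Chiu [Ch]. Every open subset of a cotangent bundle, however irregular, has an idempotent kernel, and traces of products of these kernels carry cyclic symmetry. Idempotence makes the kernels unique up to contractible choice. We can therefore globalize over a $C^0$ atlas without choosing compatible smooth approximations of its transition maps.

We apply this to the graphs of the three cyclic permutations of $M^3$. That choice is modelled on the Chen–Ruan product [CR] for $[M^3/(\mathbb Z/3)]$. Lemma 3 uses compact morphisms (see [Ef]) and the lenses of [GV]. Lemma 7 is a version of Milnor's inverse microbundle [Mi]. Section 6 is in the spirit of Borel–Serre [BS].

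## 2. Projectors in families

All sheaves are sheaves of spectra, with the six operations of [Vo]. Our spaces are locally compact, second countable, Hausdorff and finite-dimensional, so isomorphisms are detected on stalks. The microlocal theory of [KS] holds with these coefficients; see [RS] and [Z2, §3].

Put $W=T^*\mathbb R^d$. The Tamarkin category $\mathcal T$ consists of the sheaves $F$ on $\mathbb R^d_q\times\mathbb R_t$ for which $\mathbb S_{[0,\infty)}\star F\to F$ is an isomorphism, where $\star$ is convolution in $t$. Let $\mu s(F)\subset W$ be the closure of
$$\{(q,p):(q,t;\tau p,\tau)\in SS(F)\text{ for some }t\text{ and some }\tau>0\}.$$
For closed $Z\subset W$, the subcategory $\mathcal T_Z=\{F:\mu s(F)\subset Z\}$ is closed under colimits.

A *kernel* is an object of the analogous category $\mathcal K$ of sheaves on $\mathbb R^d_q\times\mathbb R^d_{q'}\times\mathbb R_t$. We write composition of kernels by juxtaposition. The unit is $\mathbf 1=\mathbb S_{\{q=q',\,t\ge0\}}$. Kernels act on $\mathcal T$, and a kernel acting by zero is zero.

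Let $T_c$ be translation in $t$, with its natural map $\eta_c:\mathrm{id}\to T_c$ for $c\ge0$. Put
$$\operatorname{Tr}_t(E)=\Gamma_c(\{q=q'\}\times\{t\};E).$$
This functor preserves colimits and satisfies $\operatorname{Tr}_t(EE')\cong\operatorname{Tr}_t(E'E)$. The maps $\eta$ give $\operatorname{Tr}_t\to\operatorname{Tr}_{t'}$ for $t\ge t'$. Since $\operatorname{Tr}_t(E)\cong\Gamma_c(\{q=q'\}\times(-\infty,t];E)$, we have $\operatorname{Tr}_0=\operatorname{colim}_{\delta\downarrow0}\operatorname{Tr}_\delta$.

We use three known results.

**(S1) Projectors** ([Z1], [KSZ, §6], [Z2]). For every open $U\subset W$ there is a fibre sequence of kernels $P_U\to\mathbf 1\to Q_U$ such that
$$Q_UF\in\mathcal T_{W\setminus U},\qquad P_UF\in{}^\perp\mathcal T_{W\setminus U}\qquad\text{for all }F\in\mathcal T.\tag{1}$$
Moreover $\mu s(P_UF)\subset\overline U$.

**(S2) Linear cut-offs** ([GS, §3], [Z2]). For $O\subset\mathbb R^d$ open, $R>0$ and $v\ne0$,
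$$P_{T^*O}=\mathbb S_{\{q=q'\in O,\ t\ge0\}},\quad P_{\{|p|<R\}}=\mathbb S_{\{t\ge R|q-q'|\}},\quad P_{\{p\cdot v>0\}}=\mathbb S_{\{q-q'\in\mathbb R_{\ge0}v,\ t\ge0\}}.$$

**(S3) Quantization** ([GKS], [GS], [KSZ]). A compactly supported Hamiltonian $H$ with flow $\psi_s$ has a family of invertible kernels $K_s$, with $K_0=\mathbf 1$ and $\mu s(K_sF)=\psi_s(\mu s(F))$. On the microsupport of the family $K_sF$, the covector dual to $s$ equals $-\tau H$. For autonomous $H$ this has two standard consequences.

* If $H\ge0$, there is a continuation map $\mathbf 1\cong\Gamma([0,1];K_\bullet)\to K_1$.
* Suppose $H\equiv c$ on $Z$ and a kernel $E$ maps $\mathcal T$ into $\mathcal T_Z$. Then the family $T_{-cs}K_sE$ is constant. Thus $K_1E\cong T_cE$, and for $H\ge0$ the continuation map on $E$ is $\eta_c$.

We need projectors depending on a merely continuous parameter.

**Lemma 1.** *Consider a flat rank $d$ vector bundle over a space $Y$, and an open subset $U$ of its fibrewise cotangent bundle. There is a fibre sequence $P_U\to\mathbf 1\to Q_U$ of families of kernels satisfying (1) in each fibre. It is unique up to contractible choice, functorial for inclusions, and compatible with pullback in $Y$ and with increasing unions.*

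*Proof.* Write $U$ as a union of sets $O_j\times V_j$, $j\geq1$, in local trivializations, listing each set infinitely often. Let $Q_j$ be the cofibre of $\mathbb S_{O_j}\boxtimes P_{V_j}\to\mathbf 1$, and put
$$Q_U=\operatorname{colim}(\mathbf 1\to Q_1\to Q_2Q_1\to\cdots).$$
Fix $y\in Y$ and $F\in\mathcal T$. Whenever $y\in O_j$, the object $Q_{U,y}F$ is the colimit of a cofinal subsequence lying in $\mathcal T_{W\setminus V_j}$. It therefore lies in $\mathcal T_{W\setminus U_y}$. The fibre of $F\to Q_{U,y}F$ is built by extensions and colimits from objects $P_{V_j}F'$ with $V_j\subset U_y$. This proves (1).

Now take any such sequences for $U\subset U'$. By (1), checked in fibres,
$$Q_{U'}P_U=Q_{U'}P_{U'}=P_{U'}Q_{U'}=0.$$
Thus $Q_{U'}$ is idempotent, composition with it is a localization, and
$$\operatorname{Hom}(P_U,Q_{U'})=\operatorname{Hom}(Q_{U'}P_U,Q_{U'})=0.$$
The space of maps $P_U\to P_{U'}$ over $\mathbf 1$ is therefore contractible. This gives uniqueness and coherent functoriality. Pullbacks and increasing colimits again satisfy (1). ∎

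A *word* $w$ is a finite product whose $i$-th letter is $P_{U_i}$ or $Q_{U_i}$. We write
$$\langle w\rangle=\operatorname{Tr}_0(w).$$
In a family over $Y$, this is a sheaf on $Y$ whose stalks are computed in the fibres.

We write $w\subset w'$ if the words have the same pattern of letters and $U_i\subset U_i'$. This gives a map $\langle w\rangle\to\langle w'\rangle$. Since $Q_\emptyset=\mathbf 1$, inserting a letter $Q_U$ is a special case.

For an embedding $f$, let $fw$ be the word with sets $f(U_i)$. In (S3), uniqueness gives $K_1P_UK_1^{-1}\cong P_{\psi_1(U)}$. Hence, for compactly supported Hamiltonian diffeomorphisms $\psi$,
$$\operatorname{Tr}_t(\psi w)\cong\operatorname{Tr}_t(w),\qquad\text{naturally in }w\text{ and }t.\tag{2}$$

**Lemma 2.** *Suppose $\lambda U_i\subset U_i$ for all $i$ and all $0<\lambda\le1$. Let $w^\infty$ be the word with sets $\bigcup_{\lambda\ge1}\lambda U_i$. Then $\langle w\rangle\to\langle w^\infty\rangle$ is an isomorphism.*

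*Proof.* Consider the family $\lambda w$ over $\lambda\in[1,\infty)$. By Lemma 1, it is the image of the constant family $w$ under
$$(\lambda,q,q',t)\mapsto(\lambda,\lambda q,\lambda q',\lambda^2t).$$
This map preserves $\{q=q',\ t=0\}$, so $\langle\lambda w\rangle$ is a constant sheaf. The inclusion $w\subset\lambda w$ thus gives a map of constant sheaves. It is an isomorphism at $\lambda=1$, hence everywhere. Now take the colimit as $\lambda\to\infty$. ∎

## 3. Invariance under local $C^0$ limits

**Lemma 3.** *Let $w\subset w'$ be words beginning with a letter $P$, with $U_i\Subset U_i'$ for every $i$. For $\delta>\delta'$, the map $\operatorname{Tr}_\delta(w)\to\operatorname{Tr}_{\delta'}(w')$ factors through a finite spectrum.*

*Proof.* **Step 1: small maps.** Call a map $A\to B$ *small* if, for every filtered diagram $(G_j)$ with colimit zero and every map $B\to G_j$, the composite $A\to G_{j'}$ is null for some $j'\ge j$. We use three properties.

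* A small map of spectra factors through a finite spectrum. Indeed, write $B=\operatorname{colim}B_j$ with $B_j$ finite, and take $G_j=B/B_j$.
* A functor with a colimit-preserving right adjoint preserves small maps.
* Suppose we have maps of cofibre sequences $A_k\to B_k\to C_k$, from $k=0$ to $k=1$ to $k=2$. If $A_1\to A_2$ and $C_0\to C_1$ are small, then so is $B_0\to B_2$. Indeed, given $B_2\to G_j$, increase $j$ until $B_1\to G_j$ factors through $C_1$, and then until $C_0\to G_j$ is null.

Call a kernel $E$ *tame* if $\eta_c:E\to T_cE$ is small for every $c>0$. Tame kernels are closed under shifts, extensions, and composition with invertible kernels.

The right adjoint of $\operatorname{Tr}_\delta$ sends a spectrum $X$ to $X_{\{q=q',\,t\ge\delta\}}[d]$, and so preserves colimits. It therefore suffices to factor $w\to w'$ through a tame kernel.

**Step 2: lenses are tame.** Let $f\le g$ be continuous functions of $(q,q')$ that agree outside a compact set. We claim that the *lens* $\mathbb S_{\{f\le t<g\}}$ is tame.

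For open sets $O\Subset O'$, the map $\mathbb S_O\to\mathbb S_{O'}$ is small in the category of all sheaves, because $\Gamma(\overline O;-)$ preserves filtered colimits. Fix $c>0$ and a large $\rho$. For $0\le r\le c$, intersect $\{t<f+r\}$ and $\{t<g+r\}$ with the open ball of radius $\rho+r$. The $r$-translate of the lens is the cofibre of the map between the constant sheaves of these two sets. Increasing $r$ gives relatively compact inclusions. The claim follows from the third property in Step 1.

**Step 3: bounded sets are torsion.** Let $U\Subset\{|p|<R\}$. Choose a bounded smooth function $h(q)\geq0$ with $|dh|>2R$ on the projection of $\overline U$. Let $c\ge\sup h$.

The map $\eta_c:\mathbf 1\to T_c\mathbf 1$ factors through $K_h=\mathbb S_{\{q=q',\,t\ge h(q)\}}$. This kernel acts on $\mu s$ by a shear that displaces $\overline U$. By (S1), $P_UK_hP_U=0$. Since $P_UP_U\cong P_U$, we get $\eta_c(P_U)=0$. Equivalently,
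$$\mathbb S_{[0,c)}\star P_U\to P_U\quad\text{has a section.}\tag{3}$$

**Step 4: a tame factor.** Choose a continuous compactly supported function $a(q)\ge0$ equal to $c$ near the projection of $\overline U$. Put $J=\mathbb S_{\{q=q',\,0\le t<a(q)\}}$. Then $JP_U\cong\mathbb S_{[0,c)}\star P_U$, so by (3) the map $P_U\to\mathbf 1$ lifts to $J$. Since $P_U\cong P_U^3$, it also lifts to
$$\Theta=J\,P_{\{|p|<R\}}\,J.$$
Write $f=R|q-q'|$, $a=a(q)$ and $a'=a(q')$. By (S2),
$$\Theta=\operatorname{fib}\big(\mathbb S_{\{f\le t<f+a'\}}\to\mathbb S_{\{f+a\le t<f+a+a'\}}\big).$$
Up to shift, this is an extension of the constant sheaves of
$$\{f\le t<f+\min(a,a')\}\quad\text{and}\quad\{f+\max(a,a')\le t<f+a+a'\}.$$
Both are lenses, because $\min(a,a')$ has compact support. So $\Theta$ is tame.

**Step 5: factoring each letter.** For $U\Subset U'$, choose $H\ge0$ compactly supported in $U'$ and equal to $c$ on $\overline U$. Let $N=\operatorname{fib}(\mathbf 1\to K_1)$.

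By (S3), $NQ_{U'}=0$, so $N\to\mathbf 1$ lifts to $P_{U'}$. By (S1) and (S3), $NP_U\cong\mathbb S_{[0,c)}\star P_U$, so by (3) the map $P_U\to\mathbf 1$ lifts to $N$. Uniqueness of maps over $\mathbf 1$ now shows that the canonical maps factor as
$$P_U\to N\to P_{U'},\qquad Q_U\to K_1\to Q_{U'},\qquad P_U\cong P_UP_U\to\Theta N\to P_{U'}.$$
Use the third factorization for the first letter of $w$, and the other two for the remaining letters. Composition with $K_1$ or $N$ preserves tameness, so the intermediate kernel is tame. ∎

**Proposition 4.** *Let $B\subset W$ be an open ball and $Y$ a topological manifold. Let $f_y:\overline B\to W$, $y\in Y$, be a continuous family of injective maps, each a uniform limit of compactly supported Hamiltonian diffeomorphisms. Let $w$ be a word beginning with $P$, with all its sets in $B$, such that $\langle w\rangle$ is a finite spectrum.*

1. *The sheaf $\langle fw\rangle$ on $Y$ is locally constant, with stalks isomorphic to $\langle w\rangle$.*
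2. *If $w\subset w'$ are two such words and $\langle w\rangle\to\langle w'\rangle$ is an isomorphism, then so is $\langle fw\rangle\to\langle fw'\rangle$.*

*Proof.* The families $f(U_i)$ are open by invariance of domain. Choose exhaustions $U_i^1\Subset U_i^2\Subset\cdots$ of the sets $U_i$, giving words $w^k$. Choose a strictly decreasing sequence $\delta_k\to0$. For an embedding $g$ put $A_k(g)=\operatorname{Tr}_{\delta_k}(gw^k)$. Then
$$A_\infty(g):=\operatorname{colim}_kA_k(g)=\langle gw\rangle.$$

First take $g=\mathrm{id}$. Since $A_\infty$ is finite, the maps $p_k:A_k\to A_\infty$ have compatible sections $s_k$ for large $k$. By Lemma 3, $A_k\to A_{k+1}$ factors through a map $j:C\to A_{k+1}$ with $C$ finite. The maps $j$ and $s_{k+1}p_{k+1}j$ agree in the colimit, hence in some $A_l$. Thus $A_k\to A_l$ equals $s_lp_k$. After passing to a subsequence we have:

$(*)$ Each $A_k\to A_\infty$ has a section, and has the same kernel on $\pi_*$ as $A_k\to A_{k+1}$.

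By (2), $(*)$ holds for every compactly supported Hamiltonian diffeomorphism $\psi$, with the same subsequence.

Call embeddings $g,g'$ *$\ell$-close* if $g(\overline{U_i^k})\subset g'(U_i^{k+1})$ and $g'(\overline{U_i^k})\subset g(U_i^{k+1})$ for all $i$ and all $k\le\ell$. By degree theory this is a $C^0$-open condition in each embedding, and it holds when $g=g'$.

Fix $y$ and write $E_k=\pi_*A_k(f_y)$ and $D_k=\pi_*A_k(\psi)$. If $\psi$ is $\ell$-close to $f_y$, inclusions give compatible maps $E_k\to D_{k+1}$ and $D_k\to E_{k+1}$ for $k\le\ell$.

*Claim: for $k\ge2$, the map $E_k\to E_\infty$ is onto and has the same kernel as $E_k\to E_{k+3}$.*

Given $l\ge k$, choose $\psi$ to be $(l+3)$-close to $f_y$. If an element of $E_k$ dies in $E_l$, its image in $D_{k+1}$ dies in $D_{l+1}$. By $(*)$ it dies in $D_{k+2}$, so the original element dies in $E_{k+3}$. Next, the image in $D_{l+2}$ of any element of $E_l$ comes from $D_{k-1}$, again by $(*)$. Its image in $E_{l+3}$ therefore comes from $E_k$. This proves the claim.

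Now let $\psi$ be any approximation that is $10$-close to $f_y$. The map $D_4\to E_\infty$ is onto, because $E_3\to E_\infty$ factors through it. An element of its kernel dies in $E_8$, hence in $D_9$. Conversely, an element of $D_4$ that dies in $D_\infty$ dies in $D_5$, hence in $E_6$. So
$$D_\infty\text{ and }E_\infty\text{ are the same quotient of }D_4.\tag{4}$$

A single $\psi$ is $10$-close to all $f_y$ with $y$ near a given point. Over that neighbourhood, the section from $(*)$ and the inclusion $\psi w^4\subset fw$ give maps of sheaves
$$\langle w\rangle\to A_4(\psi)\to\langle fw\rangle,$$
where the first two sheaves are constant. By (4), the composite is an isomorphism on every stalk. This proves part 1.

For part 2, choose nested exhaustions for $w$ and $w'$, a common subsequence, and a common $\psi$. The identification (4) is then compatible with $w\subset w'$, and (2) applies. ∎

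## 4. The linear model

Let $V=\mathbb R^{2n}\times\mathbb R^{2m}$, with coordinates $(a,b)$. Take
$$W=V^3\times\overline V^{\,3}=T^*\mathbb R^d,\qquad d=6(n+m),$$
where the bar reverses the symplectic form. A permutation $g$ of $\{1,2,3\}$ defines the linear Lagrangian
$$\{a_i'=a_{g(i)},\ b_i'=b_i\ \text{ for } i=1,2,3\}\subset W.$$
Write $L_0,L_1,L_2$ for the Lagrangians of the three even permutations, and $L_*$ for that of one fixed transposition.

Each $L_i$ is the conormal bundle of a subspace $A_i\subset\mathbb R^d$, defined by the same equations. Any two of $A_0,A_1,A_2$ meet in the same subspace $C\subset A_*$. The three spaces $(A_*\cap A_i)/C$, $i=0,1,2$, have dimension $n$ and are pairwise complementary in $A_*/C$.

The group $\mathbb Z/3$ cyclically permutes the indices of all coordinates. It preserves $L_0,L_1,L_2$. The representation $A_2/C$ is the sum of $n$ copies of the standard two-dimensional real representation.

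Let $B\subset W$ be an open ball centred at $0$. In this section put $Q_i=Q_{B\setminus L_i}$ and $\widehat Q_i=Q_{W\setminus L_i}$. For a string $I=i_1\dots i_k$ in the symbols $0,1,2,*$, set
$$w_I(B)=P_BQ_{i_1}\cdots Q_{i_k}.$$

**Lemma 5.**

1. *The spectrum $\langle w_I(B)\rangle$ is a shift of $\mathbb S$. Inclusions of concentric balls induce isomorphisms.*
2. *The insertions $01\to01{*}{*}$ and $012\to01{*}2{*}$ induce isomorphisms.*
3. *In the family over $\Lambda$ associated with the $\mathbb Z/3$-action, the map $\langle w_{01}\rangle\to\langle w_{012}\rangle$ is the tensor product of $\langle w_{01}\rangle$ with the zero section $\mathbb S\to S^{n\nu}$.*

*Proof.* By Lemma 2, $\langle w_I(B)\rangle\cong\langle\widehat Q_{i_1}\cdots\widehat Q_{i_k}\rangle$, naturally in $B$ and for insertions.

Let $L$ be the conormal bundle of a subspace $A$, and let $F\in\mathcal T_L$. By (S2), $F$ is supported on $A\times\mathbb R$, and its convolution with any closed ray in $A$ vanishes. Writing a line as a union of two rays gives $F\cong\mathbb S_{\mathbb Rv}\star F[1]$ for nonzero $v\in A$. Thus $\mathcal T_L$ consists of the objects $\mathbb S_A\boxtimes F'$.

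The left adjoint to their inclusion is $F\mapsto\mathbb S_A\boxtimes(\Gamma_c(A;F)\otimes S^A)$. Hence, naturally under linear automorphisms,
$$Q_{W\setminus L}=\mathbb S_{A\times A\times[0,\infty)}\otimes S^A.\tag{5}$$
It follows that
$$\langle\widehat Q_{i_1}\cdots\widehat Q_{i_k}\rangle=\bigotimes_{j\in\mathbb Z/k}\Gamma_c(A_{i_j};\mathbb S_{A_{i_{j+1}}})\otimes S^{A_{i_j}}.$$
This proves part 1.

Inserting $A'$ between cyclically adjacent subspaces $A''$ and $A$ changes only one tensor factor. The change is $\Gamma_c(A'';-)$ applied to the unit
$$\mathbb S_A\to\mathbb S_{A\cap A'}\to\mathbb S_{A'}\otimes S^{A'/(A\cap A')},$$
which is restriction followed by the Thom class. Suppose $A\cap A''=C\subset A'$. After tensoring with $S^{A'\cap A''}$, the resulting map is the one-point compactification of the linear injection
$$(A'\cap A'')/C\longrightarrow A'/(A\cap A').$$

When $A'=A_*$ is inserted between two distinct members of $A_0,A_1,A_2$, this injection is an isomorphism. Together with $Q_*\cong Q_*Q_*$, this proves part 2. For $(A'',A',A)=(A_1,A_2,A_0)$, the injection is $0\to A_2/C$. This proves part 3. ∎

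Call an open round ball *good* if its centre lies in $L_*$ and its closure lies in $B$. For open $G\subset W$ put
$$F(G)=\langle P_BQ_0Q_1Q_*P_GQ_*\rangle.$$

**Lemma 6.**

1. *If $G$ is good, then $\langle P_BQ_0Q_1Q_*Q_GQ_*\rangle=0$. Equivalently, $F(G)\to F(W)$ is an isomorphism.*
2. *Let $(G_j)$ be a poset-indexed diagram of inclusions of subsets of $B\setminus L_2$, each good or empty. Suppose $\operatorname{colim}_j\mathbb S_{G_j\cap L_*}\cong\mathbb S_{(B\cap L_*)\setminus L_2}$ via the natural map. Then $\operatorname{colim}_jF(G_j)\to F(B\setminus L_2)$ is an isomorphism.*

*Proof.* (1) Let $G_0$ be the translate of $G$ centred at $0$. The linear Hamiltonian translating $G_0$ to $G$ vanishes on $L_*$. Cut it off inside $B$, away from the convex hull of $\overline G_0\cup\overline G$, and let $K$ quantize its time-one map.

The flow preserves $B\setminus L_*$, so $K$ commutes with $Q_*$. By (S3), $KQ_*\cong Q_*$. Therefore
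$$Q_*Q_GQ_*\cong Q_*KQ_{G_0}K^{-1}Q_*\cong Q_*Q_{G_0}Q_*.$$
For $G_0$, the trace vanishes by Lemma 2, because $Q_W=0$.

(2) Put $D=L_*\cap L_2$. These two Lagrangians are graphs of isometries differing by an orthogonal involution. The orthogonal complements of $D$ in them are therefore mutually orthogonal. So a unitary map carries $L_*$ to the zero section and $L_2$ to the conormal bundle of the image of $D$. On $B$, this map agrees with a compactly supported Hamiltonian diffeomorphism. By the invariance (2) we may use these new coordinates.

Put $\widehat F(G)=\langle\widehat Q_0\widehat Q_1\widehat Q_*P_G\widehat Q_*\rangle$. By (S2) and (5), for open $O\subset L_*$ we have
$$\widehat F(T^*O)\cong\widehat F(W)\otimes\Gamma_c(L_*;\mathbb S_O)[d]\cong\widehat F(W)\otimes\Sigma^\infty_+O.\tag{6}$$
Since $G_j\subset T^*(G_j\cap L_*)$, there are maps
$$\operatorname{colim}_jF(G_j)\to\operatorname{colim}_j\widehat F(T^*(G_j\cap L_*))\to\widehat F(T^*(L_*\setminus D))\to\widehat F(W\setminus L_2).$$
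Each is an isomorphism:

* For the first, when $G_j\ne\emptyset$ both terms map isomorphically to $\widehat F(W)$, by part 1, Lemma 2 and (6).
* For the second, use (6), the hypothesis, and the homotopy equivalence $(B\cap L_*)\setminus D\subset L_*\setminus D$.
* For the third, $Q_{T^*(L_*\setminus D)}\widehat Q_*$ takes values of the form $\mathbb S_D\boxtimes F'$. These already lie in $\mathcal T_{L_2}$, so this kernel maps isomorphically to $\widehat Q_2\widehat Q_*$.

The composite also factors through $F(B\setminus L_2)\to\widehat F(W\setminus L_2)$, which is an isomorphism by Lemma 2. ∎

## 5. Proof of Theorem C

### Splitting off the tangent microbundle

An *admissible family* over an open set $O\subset M$ is a germ along $O\times\{0\}$ of a continuous family of maps $f_x:(\mathbb R^{2k},0)\to(\mathbb R^{2k},0)$ with the following property. Locally in $x$, there is a fixed closed ball about $0$ on which each $f_x$ is injective and is a uniform limit of symplectic embeddings.

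A symplectic embedding of a ball agrees on any smaller concentric ball with a compactly supported Hamiltonian diffeomorphism (extension after restriction; see [MS]). Thus Proposition 4 applies to admissible families on small balls. Admissible families are closed under products and composition. They are also closed under inversion, since inverses of converging embeddings converge on compact subsets of the image [CZ, §2].

A chart $\kappa$ of $M$ gives germs $\varepsilon_x(v)=\kappa^{-1}(\kappa(x)+v)$. For two charts, the family $(\varepsilon^\beta)^{-1}\varepsilon^\alpha$ is admissible.

**Lemma 7.** *There are $m\ge0$, a finite cover of $M$ by nonempty chart domains $O_\alpha$, and admissible families $\Phi^\alpha$ of germs of $V=\mathbb R^{2n}\times\mathbb R^{2m}$ over $O_\alpha$, such that $\Phi^1=\mathrm{id}$ and*
$$(\Phi^\beta)^{-1}\Phi^\alpha=\big((\varepsilon^\beta)^{-1}\varepsilon^\alpha\big)\times\varphi'_{\beta\alpha}\tag{7}$$
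*on overlaps, for some admissible families $\varphi'_{\beta\alpha}$.*

*Proof.* Cover $M$ by finitely many nonempty compact sets, each in a chart, and add them one at a time. Suppose families satisfying (7) have been constructed near the earlier sets. Let the next set lie in a chart with germs $\varepsilon$.

Choose a continuous function $\theta:M\to[0,\pi/2]$, supported in this chart and equal to $\pi/2$ on a neighbourhood $O'$ of the new set. Let $\rho_\theta$ be the rotation of $\mathbb R^{2n}\times\mathbb R^{2m}\times\mathbb R^{2n}$ through angle $\theta$ in the first and last factors. Put
$$\varphi_\alpha=\varepsilon^{-1}\varepsilon^\alpha,\qquad\Xi^\alpha=\Phi^\alpha(\varphi_\alpha^{-1}\times1),\qquad\widetilde\Phi^\alpha=(\Xi^\alpha\times1)\,\rho_\theta\,(\varphi_\alpha\times1\times1).$$
Where $\theta=0$ we have $\widetilde\Phi^\alpha=\Phi^\alpha\times1$, so $\widetilde\Phi^\alpha$ extends over all of $O_\alpha$.

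The map $((\Xi^\beta)^{-1}\Xi^\alpha)\times 1=1\times\varphi'_{\beta\alpha}\times1$ commutes with $\rho_\theta$. So the families $\widetilde\Phi^\alpha$ satisfy (7).

Over $O'$, take the new family to be $\rho_{\pi/2}$. The map $\rho_{\pi/2}^{-1}(\Xi^\alpha\times1)\rho_{\pi/2}$ is the product of the identity of the first factor and a map of the other two. So (7) also holds on the new overlaps.

At the end, compose all families on the left with the inverse of the last one, which is a constant linear map, and number that chart first. ∎

### The spherical fibration

Shrink the cover so that all data are defined near the compact sets $\overline O_\alpha$. Let $f^\alpha$ be the family of germs of $W=V^3\times\overline V^{\,3}$ obtained by applying $\Phi^\alpha$ in all six factors.

Choose balls $B_1,B_2,\dots$ about $0\in W$, successively, so small that:

* Proposition 4 applies to $f^\alpha$ on $\overline B_\alpha$, and $\varepsilon^\alpha$ is defined on the ball of the same radius;
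* for $\alpha<\beta$ and $x\in\overline O_\alpha\cap\overline O_\beta$, we have $f_x^\beta(\overline B_\beta)\subset f_x^\alpha(B_\alpha)$, and $(f^\alpha_x)^{-1}f_x^\beta$ is given on $B_\beta$ by the product formula (7).

By the product formula, these transition maps preserve each $L_i$ and its complement. Define open subsets of $M\times W$ by
$$\Omega=\bigcup_\alpha f^\alpha(O_\alpha\times B_\alpha),\qquad U_i=\bigcup_\alpha f^\alpha\big(O_\alpha\times(B_\alpha\setminus L_i)\big).$$
Let $\alpha(x)$ be the least index with $x\in O_\alpha$. For $\alpha=\alpha(x)$, the fibres of these sets over $x$ are $f_x^\alpha(B_\alpha)$ and $f_x^\alpha(B_\alpha\setminus L_i)$.

From now on $Q_i$ denotes $Q_{U_i}$. Define sheaves on $M$ by
$$X_I=\langle P_\Omega Q_{i_1}\cdots Q_{i_k}\rangle.$$

*Each $X_I$ is a spherical fibration.* Over $O_\beta$, inclusion gives a map $\langle f^\beta w_I(B_\beta)\rangle\to X_I$. Its source is a spherical fibration by Proposition 4 and Lemma 5. At $x\in O_\beta$, put $\alpha=\alpha(x)$ and choose smaller concentric balls with
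$$f_x^\beta(B'')\subset f_x^\alpha(B')\subset f_x^\beta(B_\beta)\subset f_x^\alpha(B_\alpha).$$
These inclusions give three maps of traces. Both composites of two consecutive maps are isomorphisms, by Lemma 5(1) and Proposition 4(2). Hence all three maps are isomorphisms. The last is our map on the stalk at $x$, which proves the assertion.

The maps $f^\alpha$ commute with $\mathbb Z/3$, so $\Omega,U_0,U_1,U_2$ are invariant. They define open sets in the associated flat bundle over $M\times\Lambda$. By Lemma 1, the map $X_{01}\to X_{012}$ extends to a map of sheaves over $M\times\Lambda$, locally pulled back from $M$. Put
$$\xi=X_{012}\otimes X_{01}^{-1},$$
and let $e:\mathbb S\to\xi$ be the induced map. Choose $x_0\in O_1$. Since $f^1=\mathrm{id}$, Lemma 5(3) proves Theorem C(2).

### Identification over $M$

We now restrict to $M\times\{pt\}$. By Lemma 5(2) and Proposition 4(2), the vertical maps in
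$$\begin{array}{ccc}X_{01}&\longrightarrow&X_{012}\\ \downarrow&&\downarrow\\ X_{01**}&\longrightarrow&X_{01*2*}\end{array}$$
are isomorphisms. Write $X=X_{01**}$. For open $G\subset M\times W$, put
$$\mathcal F(G)=\langle P_\Omega Q_0Q_1Q_*P_GQ_*\rangle.$$
The fibre of the bottom map is $\mathcal F(U_2)\to X$.

Let $\mathcal L=\Omega\setminus U_*$ and $\mathcal L^\circ=\mathcal L\cap U_2$. In the charts $f^\alpha$, the projection $\pi:\mathcal L\to M$ is locally a product with $\mathbb R^d$. So $\pi^*$ has a left adjoint $\pi_\sharp$ compatible with base change [Vo]. For open $Z\subset\mathcal L$, put $h(Z)=\pi_\sharp\mathbb S_Z$. This sheaf has stalks $\Sigma^\infty_+Z_x$ and an augmentation $h(Z)\to\mathbb S$.

The subspace $L_*\cap L_2$ is cut out in $L_*$ by one equation $a_i=a_j$. Let $\mathcal D\subset\mathcal L$ be the locus where, in the charts $f^\alpha$, all unprimed coordinates except $a_i$ vanish. By (7), this is independent of the chart, and $a_i\mapsto\varepsilon_x^\alpha(a_i)$ identifies $\mathcal D$ with an open neighbourhood of the diagonal $\Delta\subset M\times M$. Its fibres are balls, and $\mathcal D\setminus\Delta\subset\mathcal L^\circ$ is a homotopy equivalence on each fibre. By excision there is a cofibre sequence
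$$h(\mathcal L^\circ)\to\mathbb S\to S^{TM}\tag{8}$$
whose second map is the zero section. It remains to prove that $\mathcal F(U_2)\cong X\otimes h(\mathcal L^\circ)$ over $X$.

Let $\mathcal G$ be the poset of open sets $G\subset U_2$ such that every nonempty fibre $G_x$ is the image under $f_x^{\alpha(x)}$ of a good ball in $B_{\alpha(x)}$.

*Every $z\in\mathcal L^\circ$ has a neighbourhood basis in $\mathcal G$.* Let $x=\pi(z)$. List the indices $\alpha\le\alpha(x)$ with $x\in\overline O_\alpha$ as $\alpha_1<\dots<\alpha_k$. Successively choose arbitrarily small good balls $G_j\subset B_{\alpha_j}$, centred at the preimages of $z$, with
$$f_x^{\alpha_{j+1}}(\overline G_{j+1})\subset f_x^{\alpha_j}(G_j).$$
These inclusions persist over a small neighbourhood $O$ of $x$. Then $\bigcup_jf^{\alpha_j}((O\cap O_{\alpha_j})\times G_j)$ belongs to $\mathcal G$, as required.

The members of $\mathcal G$ containing $z$ therefore form a cofiltered poset, whose nerve is contractible. Checking stalks gives
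$$\operatorname{colim}_{G\in\mathcal G}\mathbb S_{G\cap\mathcal L}\cong\mathbb S_{\mathcal L^\circ}.\tag{9}$$

Let $G\in\mathcal G$. If $G_x$ is empty, then $\mathcal F(G)_x=0$. Otherwise $\mathcal F(G)_x\to X_x$ is an isomorphism, because its cofibre vanishes by Lemma 6(1) and Proposition 4(1). The same two statements hold for $h(G\cap\mathcal L)\to\mathbb S$. So we have isomorphisms, natural in $G$ and compatible with the maps to $X$:
$$X\otimes h(G\cap\mathcal L)\xleftarrow{\ \sim\ }\mathcal F(G)\otimes h(G\cap\mathcal L)\xrightarrow{\ \sim\ }\mathcal F(G).$$
Taking colimits and using (9) gives a map over $X$,
$$X\otimes h(\mathcal L^\circ)\cong\operatorname{colim}_{G\in\mathcal G}\mathcal F(G)\longrightarrow\mathcal F(U_2).$$
Its source is locally constant by (8). Its target is locally constant, being the fibre of $X\to X_{01*2*}$. At $x_0$ it is an isomorphism, by Lemma 6(2) and the restriction of (9) to that fibre. Since $M$ is connected, it is an isomorphism everywhere. This proves Theorem C(1). ∎

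## 6. Proofs of Theorems A and B

### Proof of Theorem A

We use complex $K$-theory localized at $3$, on which the Adams operation $\Psi^4$ is stable. Put $z=1-\nu$. By [Ka],
$$R:=K^0(\Lambda)=\mathbb Z_{(3)}[\nu]/(\nu^3-1,\ z^{3n+1}).$$
The collapse map $M\to S^{2n}$ is a $3$-local stable equivalence. Hence
$$K^0(M\times\Lambda)=R\oplus Rx,\qquad x^2=0,\quad\Psi^4x=4^nx,\quad\Psi^4|_R=\mathrm{id}.$$

The fibration $\xi$ of Theorem C is orientable, because its restrictions to both factors are. The $3$-local cohomology of its Thom spectrum is thus concentrated in even degrees. The Atiyah–Hirzebruch spectral sequence collapses, so $\xi$ has a $K$-theory Thom class $U$.

Multiply $U$ by a unit of $R$ so that it restricts to the standard Thom class of $n\nu$ over $\{x_0\}\times\Lambda$. Then, for some $f,\rho_1\in R$,
$$e^*U=z^n+xf,\qquad\Psi^4U=(\rho_0+x\rho_1)U,\qquad\rho_0=(1+\nu+\nu^2+\nu^3)^n.$$
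Comparing coefficients of $x$ in $\Psi^4e^*U=e^*\Psi^4U$ gives
$$4^nf=\rho_0f+\rho_1z^n.\tag{10}$$

Next restrict to $M\times\{pt\}$. Under Atiyah duality, the inclusion of a fibre $S^{-2n}\to M^{-TM}$ is dual to the collapse map $M_+\to S^{2n}$. It therefore has a $3$-local retraction, so $S^{TM}$ is $3$-locally trivial.

A trivialization gives a Thom class $U'$ with $\Psi^4U'=4^nU'$. By Theorem C(1), $e^*U'$ is a unit multiple of $\chi(M)x=2x$. Write $U|_M=(a+bx)U'$, with $a\in\mathbb Z_{(3)}$ a unit. Evaluating at $\nu=1$, we find
$$f(1)\not\equiv0\pmod3,\qquad\rho_1(1)=4^n(4^n-1)\,b/a\equiv0\pmod3.\tag{11}$$

Let $\zeta$ be a primitive cube root of unity. Map $R$ to the local ring $\mathbb Z_{(3)}[\zeta]/(1-\zeta)^{n+1}$ by $\nu\mapsto\zeta$. Then $\rho_0$ maps to $1$. By (11), $f$ maps to a unit and $\rho_1$ maps to a multiple of $1-\zeta$. So (10) shows that $(1-\zeta)^{n+1}$ divides $4^n-1$.

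Let $v$ be the $3$-adic valuation of $n$. The $3$-adic valuation of $4^n-1$ is $1+v$, and $3$ is a unit times $(1-\zeta)^2$. Hence $n+1\le2+2v$, so
$$3^v\le n\le1+2v.$$
This forces $v\le1$ and $n=3^v$. ∎

### Proof of Theorem B

As above, $\xi$ is orientable. Through degree $6n$, the ring $H^*(M\times\Lambda;\mathbb F_3)$ is obtained from $H^*(M;\mathbb F_3)$ by adjoining $u=c_1(\nu)$ and an exterior class of degree one. Reduce modulo the exterior class, which is compatible with reduced powers. Write $H=H^{\mathrm{even}}(M;\mathbb F_3)$.

For a suitably oriented mod 3 Thom class $U$ of $\xi$, Theorem C gives
$$e^*U=c(u)=u^n+c_1u^{n-1}+\dots+c_n\in H[u],$$
where $c_n$ is an Euler class of $M$. These $c_i$ define the homomorphism.

Let $\mathcal P$ be the total reduced power. Write $\mathcal P^iU=q_i(u)U$ for $0\le i\le n$, and put $q(u)=\sum_i q_i(u)$. Then
$$\mathcal Pc(u)=q(u)c(u),\qquad q(0)=\sum_iq_i.$$
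Introduce formal roots by $c(u)=\prod_j(u+x_j)$. Consider the monic polynomials in $H[y]$
$$g(y)=\sum_i\mathcal P(c_i)\,y^{n-i},\qquad\tilde g(y)=\prod_j(y+x_j+x_j^3).$$
We have
$$g(u+u^3)=c(u)q(u),\qquad\tilde g(u+u^3)=c(u)\prod_j\big(1+(u+x_j)^2\big).$$

The powers $(u+u^3)^k$, $0\le k<n$, form an $H$-basis of $H[u]/(c(u))$, since they do so modulo the nilpotent ideal $H^{>0}$. The polynomial $g-\tilde g$ has degree less than $n$ and vanishes at $u+u^3$ in this quotient. Hence $g=\tilde g$, which says that the reduced powers of the $c_i$ obey the universal formulas.

Finally, cancel the monic polynomial $c(u)$ and set $u=0$. This gives $\sum_iq_i=\prod_j(1+x_j^2)$, the image of the total Pontryagin class. ∎

## References

* [BS] A. Borel, J.-P. Serre, *Groupes de Lie et puissances réduites de Steenrod*, Amer. J. Math. 75 (1953).
* [Ch] S.-F. Chiu, *Nonsqueezing property of contact balls*, Duke Math. J. 166 (2017).
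* [CR] W. Chen, Y. Ruan, *A new cohomology theory of orbifold*, Comm. Math. Phys. 248 (2004).
* [CZ] D. Cristofaro-Gardiner, Boyu Zhang, *Topological symplectic manifolds and bi-Lipschitz structures*, arXiv:2603.07731.
* [Ef] A. Efimov, *K-theory and localizing invariants of large categories*, arXiv:2405.12169.
* [GKS] S. Guillermou, M. Kashiwara, P. Schapira, *Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems*, Duke Math. J. 161 (2012).
* [GS] S. Guillermou, P. Schapira, *Microlocal theory of sheaves and Tamarkin's non displaceability theorem*, arXiv:1106.1576.
* [GV] S. Guillermou, C. Viterbo, *The singular support of sheaves is γ-coisotropic*, Geom. Funct. Anal. 34 (2024).
* [Jo] D. Joksimović, *No symplectic-Lipschitz structures on $S^{2n\ge4}$*, arXiv:2106.04290.
* [Ka] T. Kambe, *The structure of $K_\Lambda$-rings of the lens space and their applications*, J. Math. Soc. Japan 18 (1966).
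* [KS] M. Kashiwara, P. Schapira, *Sheaves on Manifolds*, Springer, 1990.
* [KSZ] C. Kuo, V. Shende, Bingyu Zhang, *On the Hochschild cohomology of Tamarkin categories*, arXiv:2312.11447.
* [Mi] J. Milnor, *Microbundles I*, Topology 3, suppl. 1 (1964).
* [MS] D. McDuff, D. Salamon, *Introduction to Symplectic Topology*, 3rd ed., Oxford, 2017.
* [RS] M. Robalo, P. Schapira, *A lemma for microlocal sheaf theory in the ∞-categorical setting*, Publ. RIMS 54 (2018).
* [Ta] D. Tamarkin, *Microlocal condition for non-displaceability*, arXiv:0809.1584.
* [Vo] M. Volpe, *The six operations in topology*, arXiv:2110.10212.
* [Z1] Bingyu Zhang, *Idempotence of microlocal kernels and $S^1$-equivariant Chiu–Tamarkin invariant*, arXiv:2306.12316.
* [Z2] Bingyu Zhang, *Non-linear microlocal cut-off functors*, arXiv:2406.02725.
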